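\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cP}{\mathcal P}
\newcommand{\bg}{\overline G}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[A converse to Strebel's theorem]{A converse to Strebel's theorem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

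\begin{abstract}
We study subgroups of full cohomological dimension in cubulated hyperbolic groups. Let $G$ be such a group, of dimension $n\geqslant 2$, whose boundary is locally $(n-2)$-connected. We prove that $G$ is either a Poincar\'e duality group or has an infinite-index quasiconvex subgroup of dimension $n$. The case $n=2$ is a theorem of Wilton, who asked for converses to Strebel's theorem in higher dimensions.

The proof locates the classes of $H^n(G;\F_pG)$ along quasiconvex subgroups, and uses iterated Dehn fillings to find a finite cover in which the lifts of a hyperplane do not carry all of them. We apply the result to groups with Menger boundary and to the recognition of hyperbolic $3$-manifold groups.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Subgroups of Poincar\'e duality groups.}
An infinite-sheeted cover of a closed aspherical $n$-manifold is an open manifold, so it has the homotopy type of a complex of dimension less than $n$. Strebel showed that the resulting drop in cohomological dimension is a consequence of duality alone.

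\begin{theorem}[{Strebel \cite{Str}}]\label{thm:strebel}
Every infinite-index subgroup of a PD$(n)$-group has cohomological dimension less than $n$.
\end{theorem}

Here PD$(n)$-groups may be non-orientable. The theorem also holds with coefficients in a field.

\subsection{The converse in dimension two.}
For $n=2$, Theorem \ref{thm:strebel} says that the infinite-index subgroups of a surface group are free. Whether this property singles out surface groups among one-ended hyperbolic groups is a well-known question of Whyte, closely related to Gromov's question on surface subgroups. It was answered by Wilton for \emph{cubulated} groups, that is, for fundamental groups of compact non-positively curved cube complexes.

\begin{theorem}[{Wilton \cite[Theorem A]{Wil}}]\label{thm:wilton}
A cubulated hyperbolic group that is neither free nor a surface group has a one-ended quasiconvex subgroup of infinite index.
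\end{theorem}

The substance of the theorem lies in dimension two. Its proof analyses free and cyclic splittings, and the subgroup is shown to be large by showing that it is not free. This gives no lower bound on its dimension beyond two.

\subsection{Motivation: higher dimensions.}
Wilton interprets Theorem \ref{thm:wilton} as a converse to Strebel's theorem. He records a counterexample to one natural generalisation \cite[\S5]{Wil}, and asks whether converses of this kind hold in higher dimensions \cite[\S6]{Wil}. Pseudomanifolds show that one-endedness is no longer enough.

\begin{example}[{compare \cite[\S5]{Wil}}]\label{eg:pseudo}
Take a right-angled Coxeter group whose nerve is a flag-no-square triangulation of a closed orientable surface of positive genus, and let $G$ be its commutator subgroup. Then $G$ is cubulated, hyperbolic and one-ended. By \cite[Theorem 8.5.1]{Dav}, we have $\cd(G)=3$, $H^3(G;\Z G)\cong\Z$ and $H^2(G;\Z G)\neq0$. So $G$ is not a PD$(3)$-group. However, Strebel's argument uses only the top cohomology group, and it shows that every infinite-index subgroup of $G$ has dimension at most $2$.
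\end{example}

\begin{question}\label{q:main}
Under what hypothesis, replacing one-endedness, does a cubulated hyperbolic group of dimension $n$ that is not a PD$(n)$-group have an infinite-index subgroup of dimension $n$?
\end{question}

A non-elementary hyperbolic group is one-ended exactly when its boundary is locally connected \cite{BM,Swa}. We show that the $n$-dimensional version of this local condition suffices, for every $n$.

\section{Statements of main results}

\subsection{Subgroups of full dimension.}
A space is \emph{locally $r$-connected} if every neighbourhood $U$ of a point contains a neighbourhood $V$ of that point such that each map $S^j\to V$ with $j\leqslant r$ is null-homotopic in $U$.

\begin{theo}\label{thm:A}
Let $G$ be a cubulated hyperbolic group with $\cd(G)=n\geqslant2$. Suppose that $\partial G$ is locally $(n-2)$-connected. Then exactly one of the following holds.
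\begin{enumerate}
\item[(i)] $G$ is a PD$(n)$-group.
\item[(ii)] $G$ has a quasiconvex subgroup $A$ of infinite index with $\cd(A)=n$.
\end{enumerate}
\end{theo}

For $n=2$ this is the two-dimensional case of Theorem \ref{thm:wilton}, with a different proof. To our knowledge it is new for every $n\geqslant3$. By Example \ref{eg:pseudo}, the hypothesis cannot be weakened to local $(n-3)$-connectedness when $n=3$. We do not decide whether it can be replaced by the global hypothesis that $G$ is a duality group, and our proof makes essential use of the cubulation.

Theorem \ref{thm:A} is deduced from a version over finite fields, where only the cohomological form of local connectedness is needed (Definition \ref{def:clc}).

\begin{theo}\label{thm:B}
Let $k$ be a finite field and let $G$ be a cubulated hyperbolic group with $\cd_k(G)=n\geqslant2$. Suppose that $\partial G$ is $clc^{n-2}$ over $k$. Then either $G$ is a PD$(n)$-group over $k$, or $G$ has a quasiconvex subgroup $A$ of infinite index with $\cd_k(A)=n$.
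\end{theo}

The following consequences are proved in Section \ref{sec:apps}.

\begin{corollary}\label{cor:menger}
Let $G$ be a cubulated hyperbolic group whose boundary is the universal Menger compactum of dimension $m\geqslant1$. Then $G$ has an infinite-index quasiconvex subgroup whose limit set has dimension $m$.
\end{corollary}

\begin{corollary}\label{cor:three}
A cubulated hyperbolic group $G$ is the fundamental group of a closed hyperbolic $3$-manifold if and only if $\cd(G)=3$, the boundary $\partial G$ is locally $1$-connected, and every infinite-index quasiconvex subgroup of $G$ has dimension at most $2$.
\end{corollary}

\subsection{Relations in finite quotients.}
We need finite quotients in which given quasiconvex subgroups satisfy no short relations other than those they satisfy in $G$.

\begin{theo}\label{thm:C}
Let $G$ be a virtually compact special hyperbolic group, let $Q_1,\dots,Q_m$ be quasiconvex subgroups, let $S\subseteq G$ be finite and let $\ell\geqslant1$. There is a finite-index normal subgroup $N\lhd G$ with the following property. If $l\leqslant\ell$ and
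\[ s_0q_1s_1\cdots q_ls_l\in N,\qquad s_i\in S,\quad q_i\in Q_{j_i},\]
then there are $q_i'\in q_i(N\cap Q_{j_i})$ such that $s_0q_1's_1\cdots q_l's_l=1$.
\end{theo}

The theorem contains the separability of products of quasiconvex subgroups \cite{Min}, and it is close in spirit to the connected intersection theorems of Haglund--Wise \cite{HW12} and Shepherd \cite{She}. Its proof follows the induction on height of Agol--Groves--Manning \cite{AGM,Ago}. Related applications of Dehn filling to families of subgroups appear in \cite{GM23} and \cite[Theorem E]{BRR}.

\subsection{Ideas of the proofs.}
As in \cite{Wil}, the subgroup $A$ is obtained by cutting a finite cover along a hyperplane. Put $D=H^n(G;kG)$. The cut-open cover has a piece of dimension $n$ provided that the classes supported near the lifts of the hyperplane do not span $D$.

Local connectedness enters through one fact. If a class can be represented near each end of a long geodesic, then it can be represented in a ball of bounded radius about the middle. Since $k$ is finite, only finitely many classes can be represented in a given ball. Hence the set $\Loc(e)$ of places where a class $e\neq0$ can be represented is quasiconvex, with cocompact stabiliser. These sets play the role of the periodic cuts in \cite{Wil}, and we need no JSJ theory for them. If one of them is coarsely all of $G$, then $G$ is a Poincar\'e duality group.

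Otherwise, choose a class $d$ located far from the hyperplane, and suppose that it is a sum of classes carried by lifts of the hyperplane. Hyperbolicity forces two terms of this relation to be located close to each other. In the cover given by Theorem \ref{thm:C}, two such terms are carried by a single lift, so the sum can be shortened. This leads to a contradiction.

\subsection{Plan of the paper.}
Section \ref{sec:prelim} collects what we need about boundaries, duality and Dehn fillings. Theorem \ref{thm:C} is proved in Section \ref{sec:quot}. The sets $\Loc(e)$ are studied in Section \ref{sec:loc}. Theorems \ref{thm:B} and \ref{thm:A} are proved in Section \ref{sec:main}, and the corollaries in Section \ref{sec:apps}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Hyperbolic groups}
A hyperbolic group $G$ carries a fixed $\delta$-hyperbolic word metric $d$, and $(x|y)_o$ denotes the Gromov product, extended to $\partial G$. The symbols $\lesssim$, $\gtrsim$ and $\approx$ denote relations that hold up to an additive error depending only on $\delta$. Thus
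\[ (x|z)_o\gtrsim\min\{(x|y)_o,(y|z)_o\}.\]
If $Y$ is $\lambda$-quasiconvex and $p\in Y$ is a nearest point to $x$, then
\begin{equation}\label{eq:proj}
(y|p)_x\gtrsim d(x,p)-\lambda\qquad\text{for all }y\in Y.
\end{equation}

We write $\Lambda Y\subseteq\partial G$ for the limit set of $Y\subseteq G$, and $P^g=gPg^{-1}$. In a non-elementary hyperbolic group, the limit set of an infinite-index quasiconvex subgroup is nowhere dense, and the pairs of fixed points of loxodromic elements are dense in $\partial G\times\partial G$. Cubulated hyperbolic groups are torsion-free and virtually compact special \cite{Ago}. Virtually compact special groups are residually finite \cite{HW08}.

\subsection{Cohomology of the boundary}
Cohomology of compact spaces means \v Cech cohomology. For a torsion-free hyperbolic group $G$, and for $R=\Z$ or a field, Bestvina and Mess \cite{BM} give $G$-equivariant isomorphisms
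\begin{equation}\label{eq:BM}
H^j(G;RG)\cong\widetilde H^{j-1}(\partial G;R),
\end{equation}
and show that $\dim\partial G=\cd(G)-1$.

\begin{definition}\label{def:clc}
A compact metrisable space is $clc^r$ \emph{over} a field $k$ if every closed neighbourhood $U$ of a point contains a closed neighbourhood $V$ of that point such that $\widetilde H^j(U;k)\to\widetilde H^j(V;k)$ is zero for all $j\leqslant r$.
\end{definition}

A locally $r$-connected compact metrisable space is $clc^r$ over every field, because \v Cech and singular cohomology of its open subsets agree in degrees at most $r$; see \cite[Chapter III]{Bre}.

\begin{lemma}\label{lem:finite}
Let $X$ be compact, metrisable and $clc^{r}$ over $k$.
\begin{enumerate}
\item[(i)] $H^j(X;k)$ is finite-dimensional for $j\leqslant r$.
\item[(ii)] If $Z,Z'\subseteq X$ are closed and their interiors cover $X$, then the classes in $H^{r+1}(X;k)$ that vanish on both $Z$ and $Z'$ form a finite-dimensional space.
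\end{enumerate}
\end{lemma}

\begin{proof}
By Wilder's finiteness theorem \cite[\S II.17]{Bre}, the restriction map $H^j(Y;k)\to H^j(Y_0;k)$ has finite rank whenever $j\leqslant r$ and $Y_0\subseteq\operatorname{int}Y$ are closed sets. Taking $Y_0=Y=X$ gives (i).

For (ii), choose closed sets $Z_0\subseteq\operatorname{int}Z$ and $Z_0'\subseteq\operatorname{int}Z'$ that cover $X$. A class vanishing on $Z$ and $Z'$ is the Mayer--Vietoris coboundary of a class in $H^r(Z\cap Z';k)$. By naturality, it is also the coboundary of the restriction of that class to $Z_0\cap Z_0'$. These restrictions form a finite-dimensional space.
\end{proof}

A group of type $FP$ over a field $k$ is a PD$(j)$-group over $k$ if $H^*(G;kG)$ is one-dimensional and lies in degree $j$. The next lemma is a case of a theorem of Farrell \cite{Far}. We include a short proof.

\begin{lemma}\label{lem:farrell}
Let $G$ be of type $FP$ over a field $k$, and let $j$ be the least degree with $H^j(G;kG)\neq0$. If some non-zero element of $H^j(G;kG)$ has a finite $G$-orbit, then $G$ is a PD$(j)$-group over $k$.
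\end{lemma}

\begin{proof}
Passing to a finite-index subgroup does not change the vector spaces $H^*(G;kG)$, so we may assume that the element is fixed. Put $n=\cd_k(G)$. This is the global dimension of $kG$, and $H^n(G;kG)\neq0$.

Let $C$ be the $kG$-dual of a finite projective resolution of $k$. Since $C$ has no cohomology below degree $j$, the fixed element defines a morphism $k[-j]\to C$ in the derived category that is injective on $H^j$. Its cone $C'$ has cohomology only in degrees at least $j$. Hence $\Ext^a(C',kG)=0$ for $a>n-j$, and the map
\[ \Ext^{n-j}(C,kG)\to\Ext^{n-j}(k[-j],kG)=H^n(G;kG)\]
is onto. By biduality, its domain is $k$ if $n=j$ and zero otherwise. So $n=j$ and $H^n(G;kG)$ is one-dimensional.
\end{proof}

\subsection{Dehn fillings}
Let $G$ be hyperbolic and let $\cP$ be a finite almost malnormal family of infinite quasiconvex subgroups. Then $G$ is hyperbolic relative to $\cP$. Its \emph{cusped space} $X$ is a Gromov hyperbolic graph, obtained from a Cayley graph by attaching a combinatorial horoball to each coset $gP$ \cite{GM08}. The stabiliser of that horoball is $P^g$, and the \emph{depth} of a point is its distance from the Cayley graph.

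A \emph{filling} is a quotient $\bg=G/K$, where $K$ is the normal closure of subgroups $N_P\lhd P$, $P\in\cP$, called the \emph{filling kernels}. A statement holds for \emph{sufficiently long} fillings if it holds whenever the $N_P$ avoid some fixed finite subset of $G\smallsetminus\{1\}$. For a subgroup $Q\leqslant G$, a filling is a \emph{$Q$-filling} if $N_P^g\leqslant Q$ whenever $Q\cap P^g$ is infinite.

\begin{theorem}\label{thm:fill}
In this setting the following hold.
\begin{enumerate}
\item[(i)] \textup{(Osin \cite{Osi}, Groves--Manning \cite{GM08})} For sufficiently long fillings, $K\cap P=N_P$ for each $P\in\cP$.
\item[(ii)] \textup{(Greendlinger Lemma \cite[\S6]{GM23})} Given $\Delta>0$, all sufficiently long fillings have the following property. If $w\in K\smallsetminus\{1\}$ and $\gamma$ is a geodesic in $X$ from $1$ to $w$, then there are a horoball $B$ in which $\gamma$ reaches depth $\Delta$, and an element $u\in K\cap\Stab(B)$, such that $d_X(1,uw)<d_X(1,w)$.
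\item[(iii)] \textup{(Manning--Mart\'inez-Pedroza \cite[Appendix]{MM})} For each quasiconvex subgroup $Q$ there is $\Delta_Q$ such that, if a geodesic in $X$ with endpoints in $Q$ reaches depth $\Delta_Q$ in a horoball $B$, then $Q\cap\Stab(B)$ is infinite.
\item[(iv)] \textup{(Wise's Malnormal Special Quotient Theorem \cite{Wis})} If $G$ is virtually compact special, then there are finite-index subgroups $P'\leqslant P$ such that $\bg$ is hyperbolic and virtually compact special whenever each $N_P$ has finite index in $P'$.
\end{enumerate}
\end{theorem}

The \emph{height} of $H\leqslant G$ is the largest number of distinct cosets $g_iH$ such that $\bigcap_i H^{g_i}$ is infinite. It is finite if $H$ is quasiconvex.

\begin{theorem}[{Agol--Groves--Manning \cite{AGM}, \cite[Appendix]{Ago}}]\label{thm:height}
Let $H$ be a quasiconvex subgroup of height $h\geqslant1$ in a hyperbolic group. Let $\cP$ consist of representatives of the conjugacy classes of commensurators of minimal infinite intersections of conjugates of $H$. Then $\cP$ is a finite almost malnormal family of quasiconvex subgroups. Every filling whose kernels lie in suitable finite-index subgroups of the $P\in\cP$ is an $H$-filling. For sufficiently long $H$-fillings with finite-index kernels, the quotient is hyperbolic and the image of $H$ is quasiconvex of height less than $h$.
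\end{theorem}

\section{Relations in finite quotients}\label{sec:quot}

In this section we prove Theorem \ref{thm:C}. Say that a normal subgroup $N\lhd G$, of any index, \emph{lifts relations} if it has the property stated in that theorem. We first treat a single filling.

\begin{lemma}\label{lem:onefill}
Let $G$ and $\cP$ be as in Theorem \ref{thm:fill}, and fix quasiconvex subgroups $Q_1,\dots,Q_m$, a finite set $S$ and $\ell\geqslant1$. If a sufficiently long filling is a $Q_j$-filling for every $j$, then its kernel $K$ lifts relations.
\end{lemma}

\begin{proof}
Let $w=s_0q_1s_1\cdots q_ls_l\in K$ with $l\leqslant\ell$. We argue by induction on $d_X(1,w)$, and may assume that $w\neq1$. Put $g_i=s_0q_1\cdots q_{i-1}s_{i-1}$. The factorisation of $w$ defines a geodesic polygon in $X$ with at most $2\ell+2$ sides. One side is a geodesic $\gamma$ from $1$ to $w$. Each of the others either has bounded length or joins $g_i$ to $g_iq_i$ for some $i$.

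The side $\gamma$ lies within a bounded distance of the union of the other sides, where the bound depends only on $X$ and $\ell$. So there is $\Delta$, independent of $w$ and of the filling, with the following property: if $\gamma$ reaches depth $\Delta$ in a horoball $B$, then some side $[g_i,g_iq_i]$ reaches depth $\max_j\Delta_{Q_j}$ in $B$.

Take $B$ and $u$ from Theorem \ref{thm:fill} (ii) for this $\Delta$, and write $\Stab(B)=P^g$. By (iii), $Q_{j_i}^{g_i}\cap P^g$ is infinite for some $i$. By (i) and the definition of a $Q_{j_i}$-filling, $u\in N_P^g\leqslant Q_{j_i}^{g_i}$. The product $uw$ is obtained from $w$ by replacing $q_i$ with
\[ (g_i^{-1}ug_i)\,q_i\in q_i(K\cap Q_{j_i}).\]
Since $d_X(1,uw)<d_X(1,w)$, the lemma follows by induction.
\end{proof}

Theorem \ref{thm:height} concerns one subgroup, so we encode the family $Q_1,\dots,Q_m$ in a single subgroup. Let $F$ be free on $t_1,\dots,t_m$ and put
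\[ H=Q_1^{t_1}*\dots*Q_m^{t_m}\leqslant G*F.\]
This is a quasiconvex subgroup of the hyperbolic group $G*F$, and $H\cap G^{t_j}=Q_j^{t_j}$. Define the \emph{complexity} of the family to be $0$ if all $Q_j$ are finite, and the height of $H$ otherwise.

\begin{lemma}\label{lem:complexity}
Let $G$, the $Q_j$, $S$ and $\ell$ be as in Theorem \ref{thm:C}, and suppose that the complexity is positive. Then there is a virtually compact special hyperbolic quotient $\bg=G/K$ such that $K$ lifts relations, and the images $\overline Q_j$ are quasiconvex and form a family of smaller complexity.
\end{lemma}

\begin{proof}
If $H$ has height one, then the infinite $Q_j$ form an almost malnormal family $\cP$ in $G$. Choose a long filling with finite-index kernels as in Theorem \ref{thm:fill} (iv), which is possible by residual finiteness. It is a $Q_j$-filling for all $j$, and all $\overline Q_j$ are finite. Lemma \ref{lem:onefill} finishes this case.

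Suppose now that $H$ has height at least two.

We claim that for $g\notin H$ the group $H\cap H^g$ fixes a vertex of the Bass--Serre tree of $G*F$. The edges of this tree are the elements of $G*F$. The $H$-translates of the edges $t_1,\dots,t_m$ form an $H$-invariant subtree $T_H$, and these $m$ edges are the only edges of $T_H$ at the vertex $F$.

If the claim fails, then $H\cap H^g$ contains a hyperbolic element, whose axis lies in $T_H\cap gT_H$. The axis passes through a vertex $hF=gh'F$ with $h,h'\in H$. Put $f=h^{-1}gh'\in F$. Comparing the two edges of the axis at this vertex gives $t_i=ft_a$ and $t_j=ft_b$ for some $i\neq j$ and some $a,b$. Then $t_i^{-1}t_j=t_a^{-1}t_b$, so $a=i$ and $f=1$. This means $g\in H$, a contradiction.

Since the height is at least two, every minimal infinite intersection of conjugates of $H$ is conjugate into some $H\cap H^g$ with $g\notin H$. By the claim, it is conjugate into $G$. So is its commensurator, because edge stabilisers are trivial. We may therefore choose the family $\cP$ of Theorem \ref{thm:height} inside $G$.

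Take an $H$-filling with finite-index kernels which is long enough for Theorem \ref{thm:height} and Lemma \ref{lem:onefill}, and which satisfies Theorem \ref{thm:fill} (iv) for $G$. It has the form $G*F\to\bg*F$. As $H\cap G^{t_j}=Q_j^{t_j}$, the filling $G\to\bg$ is a $Q_j$-filling for each $j$, so its kernel lifts relations. The image of $H$ is the free product of the groups $\overline Q_j^{\,t_j}$. It is quasiconvex and has smaller height than $H$. Finally, $\overline Q_j^{\,t_j}$ is the intersection of this image with $\bg^{\,t_j}$, so $\overline Q_j$ is quasiconvex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We use induction on the complexity. If all $Q_j$ are finite, there are finitely many products $s_0q_1\cdots q_ls_l$ with $l\leqslant\ell$. By residual finiteness we can choose $N$ to contain none of the non-trivial ones.

Otherwise take $\bg=G/K$ from Lemma \ref{lem:complexity}. By induction there is a finite-index subgroup $\overline N\lhd\bg$ that lifts relations for the images of the $Q_j$ and of $S$. Let $N$ be its preimage, and note that $N\cap Q_j$ maps onto $\overline N\cap\overline Q_j$. Given a product in $N$, we can therefore multiply its factors $q_i$ by elements of $N\cap Q_{j_i}$ to obtain a product in $K$. Since $K$ lifts relations and $K\leqslant N$, a second such modification gives the identity.
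\end{proof}

We will use the theorem in a geometric form. Fix finitely many pairs $(Y,Q)$, where $Q\leqslant G$ is quasiconvex and $Y\subseteq G$ is a non-empty finite union of cosets $Qg$. A \emph{piece} is a translate $gY$ of one of these sets, and the \emph{group} of this piece is $Q^g$.

\begin{corollary}\label{cor:chain}
Let $G$ be hyperbolic and virtually compact special. For every $R>0$ there is a finite-index subgroup $N\lhd G$ with the following property. Let $x\in G$ and $\nu\in N$, and let $Y_1,\dots,Y_l$ be pieces, $l\leqslant3$, such that consecutive terms of
\[ x,\ Y_1,\ \dots,\ Y_l,\ \nu x\]
are at distance at most $R$. Then $\nu=\nu_l\cdots\nu_1$, where $\nu_i\in N$ lies in the group of $Y_i$.
\end{corollary}

\begin{proof}
There is $r$ such that each $Y_i$ lies in the $r$-neighbourhood of a coset $g_iQ_{j_i}$, where $Q_{j_i}^{g_i}$ is the group of $Y_i$. Choose $a_i,b_i\in g_iQ_{j_i}$ so that the elements
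\[ s_0=x^{-1}a_1,\qquad s_i=b_i^{-1}a_{i+1}\ \ (0<i<l),\qquad s_l=b_l^{-1}\nu x\]
have length at most $R+2r$. With $q_i=a_i^{-1}b_i$, we have $s_0q_1s_1\cdots q_ls_l=x^{-1}\nu x$.

Let $N$ be given by Theorem \ref{thm:C}, with $\ell=3$ and $S$ the ball of radius $R+2r$. We obtain $u_i\in N\cap Q_{j_i}$ with $s_0q_1u_1s_1\cdots q_lu_ls_l=1$. Since $s_0q_1\cdots s_{i-1}q_i=x^{-1}b_i$, this equation reads
\[ (b_1u_1b_1^{-1})\cdots(b_lu_lb_l^{-1})\,\nu=1.\]
Take $\nu_i=b_iu_i^{-1}b_i^{-1}$.
\end{proof}

\section{Locating top-dimensional classes}\label{sec:loc}

Throughout this section $k$ is a finite field, $G$ is a torsion-free hyperbolic group with $\cd_k(G)=n\geqslant2$, and $\partial G$ is $clc^{n-2}$ over $k$. No cubulation is needed here.

\subsection{Supports}\label{sec:supp}
As $G$ has a finite classifying space, there is a resolution
\[ 0\to C_n\xrightarrow{\ \partial\ }C_{n-1}\to\dots\to C_0\to k\to0\]
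by finitely generated free left $kG$-modules \cite[Chapter VIII]{Bro}. Let $I$ be a basis of $C_n$. We identify $\Hom_{kG}(C_n,kG)$ with the finitely supported functions $G\times I\to k$, on which $G$ acts by left translation. Then
\[ D=H^n(G;kG)\cong H^{n-1}(\partial G;k)\]
is the quotient of this space by the image of the transpose of $\partial$. Let $E\subseteq D$ be the image of the functions supported on $\{1\}\times I$. For $Y\subseteq G$ put
\[ D(Y)=\sum_{y\in Y}yE.\]
Thus $D(G)=D$, $D(gY)=gD(Y)$ and $D(Y\cup Y')=D(Y)+D(Y')$.

The following lemma is the only place in this section where local connectedness is used.

\begin{lemma}\label{lem:gate}
There are $L>0$ and a finite subspace $E'\subseteq D$ containing $E$ with the following property. Let $x$ be a vertex on a geodesic $[p,q]$, and let $Y,Y'\subseteq G$ satisfy
\[ (y|p)_x\geqslant L\ \text{ for all }y\in Y,\qquad (y'|q)_x\geqslant L\ \text{ for all }y'\in Y'.\]
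Then $D(Y)\cap D(Y')\subseteq xE'$.
\end{lemma}

\begin{proof}
Since $n-1\geqslant1$, each class in $H^{n-1}(\partial G;k)$ vanishes on some neighbourhood of each point. As $E$ is finite and $\partial G$ is compact, all classes in $E$ vanish on all closed sets of small enough visual diameter. By equivariance, there is $a>0$ such that for $y\in G$ and closed $Z\subseteq\partial G$,
\begin{equation}\label{eq:small}
(\xi|\eta)_y\geqslant a\ \text{ for all }\xi,\eta\in Z\quad\Longrightarrow\quad yE\text{ vanishes on }Z.
\end{equation}

Fix an integer $b$ that is large compared with $\delta$. For $u\in G$ of length $2b$, let $Z_u$ be the closure of $\{\xi\in\partial G:(\xi|u)_1<b\}$. Suppose that $u,v$ have length $2b$ and $(u|v)_1=0$. Then $\min\{(\xi|u)_1,(\xi|v)_1\}\lesssim0$ for all $\xi$, so the interiors of $Z_u$ and $Z_v$ cover $\partial G$. By Lemma \ref{lem:finite} (ii), the classes vanishing on $Z_u$ and $Z_v$ form a finite-dimensional space $E_{u,v}$. Let $E'$ be the sum of $E$ and the finitely many spaces $E_{u,v}$. It is a finite set because $k$ is finite.

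Let $L\geqslant2b$. To check the property we may assume that $x=1$ and that $Y$ and $Y'$ are non-empty. Then $p$ and $q$ have length at least $L$. Let $u\in[1,p]$ and $v\in[1,q]$ have length $2b$.

For $y\in Y$ we have $(y|u)_1\gtrsim2b$, and for $\xi\in Z_u$ we have $(\xi|u)_1\lesssim b$. Hence $(\xi|y)_1\lesssim b$. For $\xi,\eta\in Z_u$ it follows that
\[ (\xi|\eta)_y\approx d(1,y)+(\xi|\eta)_1-(\xi|y)_1-(\eta|y)_1\gtrsim L-2b.\]
If $L$ is large enough, \eqref{eq:small} shows that $D(Y)$ vanishes on $Z_u$. In the same way $D(Y')$ vanishes on $Z_v$. So $D(Y)\cap D(Y')\subseteq E_{u,v}$.
\end{proof}

\subsection{The locus of a class}

\begin{definition}
The \emph{locus} of a non-zero class $e\in D$ is
\[ \Loc(e)=\{x\in G: e\in xE'\}.\]
\end{definition}

The locus may be empty. We have $\Loc(ge)=g\Loc(e)$, and every point of $G$ lies in only finitely many loci.

\begin{lemma}\label{lem:loc}
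There is $\kappa$ such that the following hold for all $e\neq0$ with $\Loc(e)\neq\emptyset$.
\begin{enumerate}
\item[(i)] $\Loc(e)$ is $\kappa$-quasiconvex and is a finite union of cosets $\Stab(e)g$. In particular, $\Stab(e)$ is quasiconvex and has the same limit set as $\Loc(e)$.
\item[(ii)] If $Y$ is $\lambda$-quasiconvex and $e\in D(Y)$, then $d(Y,\Loc(e))$ is bounded by a constant that depends on $\lambda$ but not on $Y$ or $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $L$ to be an integer. Choose an integer $r$ with $E'\subseteq D(B(1,r))$, where $B(x,r)$ denotes the ball about $x$. Then $e\in D(B(x,r))$ for all $x\in\Loc(e)$.

(i) Let $p,q\in\Loc(e)$, and let $x\in[p,q]$ be a vertex at distance at least $L+r$ from both ends. Lemma \ref{lem:gate}, applied to $B(p,r)$ and $B(q,r)$, gives $x\in\Loc(e)$. So $\Loc(e)$ is $\kappa$-quasiconvex with $\kappa=L+r$. The map $x\mapsto x^{-1}e$ sends $\Loc(e)$ to the finite set $E'$, and its non-empty fibres are cosets $\Stab(e)x$.

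(ii) Let $p\in Y$ and $q\in\Loc(e)$ realise the distance. Suppose that it is large, and let $x\in[p,q]$ be at distance $L+r$ from $q$. By \eqref{eq:proj}, Lemma \ref{lem:gate} applies to $Y$ and $B(q,r)$. It gives $x\in\Loc(e)$, although $x$ is closer to $Y$ than $q$ is.
\end{proof}

The next lemma says that classes located far from each other are linearly independent.

\begin{lemma}\label{lem:relation}
For every $\lambda$ there is $R$ with the following property. Let $m\geqslant1$, let $Y_0,\dots,Y_m\subseteq G$ be $\lambda$-quasiconvex, and let $e_i\in D(Y_i)$ be non-zero classes with $\Loc(e_i)\subseteq Y_i$. If $e_0+\dots+e_m=0$, then $d(Y_i,Y_j)\leqslant R$ for some $i\neq j$.
\end{lemma}

\begin{proof}
In this proof the additive errors may also depend on $\lambda$, but not on $m$ or $R$. Suppose that all the distances exceed $R$, where $R$ is a large multiple of $4$. Fix $o\in Y_0$ and let $p_j\in Y_j$ be a nearest point to $o$. Choose $i$ so that $\rho=d(o,p_i)$ is maximal, and write $p=p_i$. Then $\rho>R$. Let $x\in[o,p]$ be at distance $R/4$ from $p$. By \eqref{eq:proj},
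\begin{equation}\label{eq:near}
(y|p)_x\gtrsim R/4\qquad\text{for all }y\in Y_i.
\end{equation}

Now let $y\in Y_j$ with $j\neq i$. Put $t=(y|p)_o\leqslant\rho$, and let $z\in[o,y]$ be at distance $t$ from $o$. Then $d(z,p)\lesssim\rho-t$. The geodesic $[o,y]$ passes uniformly close to $p_j$, and from then on it stays uniformly close to $Y_j$. Therefore
\[ d(z,Y_j)\lesssim\max\{0,d(o,p_j)-t\}\leqslant\rho-t.\]
It follows that $R<d(p,Y_j)\lesssim2(\rho-t)$. Since $(y|x)_o\leqslant t$, we get
\begin{equation}\label{eq:far}
(y|o)_x=d(o,x)-(y|x)_o\geqslant\rho-R/4-t\gtrsim R/4.
\end{equation}

For large $R$, inequalities \eqref{eq:near} and \eqref{eq:far} allow us to apply Lemma \ref{lem:gate} to $Y_i$ and $\bigcup_{j\neq i}Y_j$. As $e_i=-\sum_{j\neq i}e_j$, we obtain $x\in\Loc(e_i)\subseteq Y_i$. This contradicts $d(o,x)<\rho=d(o,Y_i)$.
\end{proof}

\section{Subgroups of full dimension}\label{sec:main}

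In Sections \ref{sec:walls}--\ref{sec:avoid}, $G$ and $k$ are as in Theorem \ref{thm:B}, and we assume that $G$ is not a PD$(n)$-group over $k$. We keep the notation of Section \ref{sec:loc}.

\subsection{Walls}\label{sec:walls}
The hypotheses and the conclusion of Theorem \ref{thm:B} are unaffected by passing to a finite-index subgroup. So we may assume that $G$ is the fundamental group of a compact special cube complex with two-sided hyperplanes.

Each hyperplane gives an action of $G$ on a dual tree, with one orbit of edges and quasiconvex edge stabilisers. The combinatorial distance in the universal cover is the sum of the distances in these finitely many trees. As $G$ is infinite, it acts on one of them, say $T$, without a fixed point. This action is minimal, and so is its restriction to every finite-index subgroup. Fix a vertex $v$ and an edge $\varepsilon$ of $T$. The stabiliser $C$ of $\varepsilon$ is quasiconvex and has infinite index.

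Choose $\sigma\geqslant1$ so that, for each $i\in I$, the chain $\partial i$ involves only translates of basis elements of $C_{n-1}$ by elements of $B(1,\sigma)$. Define the \emph{wall}
\[ W=\{g\in G:\ \varepsilon\subseteq[gv,gbv]\text{ for some }b\in B(1,2\sigma)\}.\]
It is a non-empty finite union of cosets $Cg$, and in particular it is quasiconvex.

\begin{proposition}\label{prop:cut}
If $N\lhd G$ has finite index and $D(NW)\neq D$, then $G$ has a quasiconvex subgroup $A$ of infinite index with $\cd_k(A)=n$.
\end{proposition}

\begin{proof}
Choose a non-zero linear functional on $D$ that vanishes on $D(NW)$. By the description of $D$ in Section \ref{sec:supp}, this is a non-zero, possibly infinite, chain
\[ z=\sum_{(g,i)\in G\times I}z(g,i)\,gi\]
such that $\partial z=0$ and $z(g,i)=0$ for all $g\in NW$.

Remove the open edges in the orbit $N\varepsilon$ from $T$, and call the remaining subtrees $T_\alpha$. Let $z_\alpha$ be the part of $z$ consisting of the terms with $gv\in T_\alpha$. Suppose that $gi$ and $g'i'$ occur in $z$ and that their boundaries have a common term. Then $d(g,g')\leqslant2\sigma$. Since $g\notin NW$, the segment $[gv,g'v]$ contains no edge of $N\varepsilon$, so $gv$ and $g'v$ lie in the same $T_\alpha$. It follows that each $z_\alpha$ is a cycle. Fix $\alpha$ with $z_\alpha\neq0$, and let $A$ be the stabiliser of $T_\alpha$ in $N$.

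The subgroup $A$ has infinite index, since it preserves a proper subtree. It is a vertex stabiliser for the action of $N$ on the tree obtained by collapsing all the subtrees $T_\beta$. The edge stabilisers of that action are quasiconvex, so $A$ is quasiconvex \cite[Proposition 1.2]{Bow}.

As $N$ has finite index, the set $\{g:gv\in T_\alpha\}$ is a finite union of cosets $Ag$. Let $M\cong k^A\otimes_{kA}kG$ be the right $kG$-module of functions $G\to k$ supported on finitely many such cosets. Then $z_\alpha$ is a non-zero cycle in $M\otimes_{kG}C_n$. The resolution has length $n$, so Shapiro's lemma gives
\[ H_n(A;k^A)\cong H_n(G;M)\neq0.\]
Hence $\cd_k(A)=n$.
\end{proof}

\subsection{A class far from the wall}
By Lemma \ref{lem:finite} (i) and \eqref{eq:BM}, the spaces $H^j(G;kG)$ with $j<n$ are finite. If one of them were non-zero, then Lemma \ref{lem:farrell} would make $G$ a PD$(j)$-group over $k$ for some $j<n$, contrary to $\cd_k(G)=n$. So they all vanish. Applying Lemma \ref{lem:farrell} again, we see that every non-zero $e\in D$ has a stabiliser of infinite index. By Lemma \ref{lem:loc} (i), the limit set of every locus is therefore nowhere dense.

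By Lemma \ref{lem:loc} (ii), there is $r_0$ such that
\begin{equation}\label{eq:r0}
d(gW,\Loc(e))\leqslant r_0\quad\text{whenever }0\neq e\in D(gW)\text{ and }\Loc(e)\neq\emptyset.
\end{equation}
Put
\[ U=W\cup\bigcup_{0\neq e\in D(W)}\Loc(e).\]

\begin{lemma}\label{lem:faraway}
For every $R$ there is a non-zero class $e_0\in D$ such that $e_0\in D(\Loc(e_0))$ and $d(\Loc(e_0),U)>R$.
\end{lemma}

\begin{proof}
We first show that $\Lambda U\neq\partial G$. Suppose that points $x_j\in\Loc(e_j)$ converge to $\xi\in\partial G$, where the $e_j\in D(W)$ are distinct. Each ball meets only finitely many loci, so the uniformly quasiconvex sets $\Loc(e_j)$ leave every ball. Hence any sequence of points $x_j'\in\Loc(e_j)$ also converges to $\xi$, and \eqref{eq:r0} gives $\xi\in\Lambda W$. Thus $\Lambda U$ is the union of $\Lambda W$ and the sets $\Lambda\Loc(e)$ with $0\neq e\in D(W)$. These are countably many nowhere dense closed sets, so $\Lambda U\neq\partial G$ by Baire's theorem.

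Take $0\neq e\in E$. Then $1\in\Loc(e)$, so $e\in D(\Loc(e))$. Choose a loxodromic element $g$ whose attracting point $g^+$ is not in $\Lambda U$ and whose repelling point is not in $\Lambda\Loc(e)$. The sets $\Loc(g^je)=g^j\Loc(e)$ converge uniformly to $g^+$, and $g^+$ is not in the closure of the $R$-neighbourhood of $U$. So $e_0=g^je$ works for large $j$.
\end{proof}

\subsection{Avoiding the walls}\label{sec:avoid}

\begin{proposition}\label{prop:avoid}
There is a finite-index subgroup $N\lhd G$ such that $D(NW)\neq D$.
\end{proposition}

\begin{proof}
We make our choices in the following order.

By Lemma \ref{lem:loc} (i) and \eqref{eq:r0}, there is $\lambda$ such that all loci, and all sets $gW\cup\Loc(e)$ with $0\neq e\in D(gW)$, are $\lambda$-quasiconvex. Let $R$ be given by Lemma \ref{lem:relation} for this $\lambda$, and let $e_0$ be given by Lemma \ref{lem:faraway} for this $R$. Fix $x_0\in\Loc(e_0)$ and put
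\[ R'=\max\{R,\ r_0,\ d(x_0,W)\}.\]

As pieces we take the sets $gW$, with group $C^g$, and the non-empty loci $\Loc(e)$, with group $\Stab(e)$. Every non-empty locus is a translate of the locus of an element of the finite set $E'$. So, by Lemma \ref{lem:loc} (i), Corollary \ref{cor:chain} applies. Let $N$ be the subgroup it provides for the constant $R'$.

We claim that $e_0\notin D(NW)$. Otherwise there is a relation
\[ e_0+e_1+\dots+e_m=0,\qquad e_i\in D(W_i),\quad W_i=\mu_iW,\quad\mu_i\in N\quad(1\leqslant i\leqslant m).\]
Choose one with $m$ minimal. Then $m\geqslant1$ and all $e_i$ are non-zero. Put $Y_0=\Loc(e_0)$, and $Y_i=W_i\cup\Loc(e_i)$ for $i\geqslant1$. By Lemma \ref{lem:relation}, $d(Y_i,Y_j)\leqslant R$ for some $i<j$.

\medskip
\emph{Case 1: $i\geqslant1$.} Put $\nu=\mu_j\mu_i^{-1}$, so that $\nu W_i=W_j$. One of $W_i$ and $\Loc(e_i)$ is within distance $R$ of one of $W_j$ and $\Loc(e_j)$. By \eqref{eq:r0}, there is $x\in W_i$ such that consecutive terms of
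\[ x,\ \Loc(e_i),\ \Loc(e_j),\ W_j,\ \nu x\]
are at distance at most $R'$, possibly after omitting one or both of the loci. Corollary \ref{cor:chain} gives $\nu=cba$ with $a,b,c\in N$ and
\[ ae_i=e_i,\qquad be_j=e_j,\qquad cW_j=W_j.\]
Here we set $a=1$ or $b=1$ if the corresponding locus was omitted.

Now $W_j=c^{-1}\nu W_i=baW_i$. Put $W'=aW_i=b^{-1}W_j$, which is an $N$-translate of $W$. Both $e_i=ae_i$ and $e_j=b^{-1}e_j$ lie in $D(W')$. Replacing these two terms by their sum contradicts the minimality of $m$.

\medskip
\emph{Case 2: $i=0$.} Consecutive terms of
\[ x_0,\ \Loc(e_0),\ \Loc(e_j),\ W_j,\ \mu_jx_0\]
are at distance at most $R'$, where we omit $\Loc(e_j)$ if $d(\Loc(e_0),W_j)\leqslant R$. Corollary \ref{cor:chain} gives $\mu_j=cba$ with
\[ ae_0=e_0,\qquad be_j=e_j,\qquad cW_j=W_j,\]
and with $b=1$ if $\Loc(e_j)$ was omitted. As before, $W_j=baW$. Note that $a$ preserves $\Loc(e_0)$.

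If $\Loc(e_j)$ was omitted, then $W=a^{-1}W_j$ is within distance $R$ of $\Loc(e_0)$. If it was not, then $\Loc(e_j)$ is within distance $R$ of $\Loc(e_0)$. In that case the class
\[ a^{-1}e_j=a^{-1}b^{-1}e_j\]
lies in $D(W)$, and its locus is also within distance $R$ of $\Loc(e_0)$. Either way $d(\Loc(e_0),U)\leqslant R$, contrary to the choice of $e_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
If $G$ is not a PD$(n)$-group over $k$, then Propositions \ref{prop:avoid} and \ref{prop:cut} give the required subgroup.
\end{proof}

\subsection{Integer coefficients}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Theorem \ref{thm:strebel}, (i) and (ii) exclude each other. Assume that (ii) fails.

We first show that $H^*(G;\F_pG)$ has total dimension one for every prime $p$. The boundary is $clc^{n-2}$ over $\F_p$. Let $j\leqslant n$ be the least degree with $H^j(G;\F_pG)\neq0$. If $j<n$, this space is finite by Lemma \ref{lem:finite} (i) and \eqref{eq:BM}, and Lemma \ref{lem:farrell} applies. If $j=n$, then $\cd_{\F_p}(G)=n$. A subgroup $A$ with $\cd_{\F_p}(A)=n$ has $\cd(A)=n$, so Theorem \ref{thm:B} shows that $G$ is a PD$(n)$-group over $\F_p$.

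Next write $H^j=H^j(G;\Z G)\cong\widetilde H^{j-1}(\partial G;\Z)$. The space $\partial G$ has dimension $n-1$, so it has arbitrarily fine finite open covers whose nerves $P$ have dimension at most $n-1$. Local $(n-2)$-connectedness lets us map such a nerve back to $\partial G$, one skeleton at a time. In this way we obtain maps
\[ \partial G\to P\to\partial G\]
whose composition is arbitrarily close to the identity. A given \v Cech class is pulled back from a finite polyhedron, so it is fixed by all maps that are close enough to the identity. Hence every finite subset of $H^j$ is fixed pointwise by an endomorphism of $H^j$ with finitely generated image. This has two consequences.
\begin{enumerate}
\item[(a)] If $H^j$ has an element of order $p$, then $H^j/pH^j\neq0$.
\item[(b)] If $H^j$ has rank at least $r$, where $r$ is finite, then it maps onto $\Z^r$.
\end{enumerate}

Consider the universal coefficient sequences
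\[ 0\to H^j/pH^j\to H^j(G;\F_pG)\to\operatorname{Tor}(H^{j+1},\F_p)\to0.\]
By (a), an element of order $p$ in $H^j$ would make $H^*(G;\F_pG)$ non-zero in both degrees $j-1$ and $j$. So all $H^j$ are torsion-free. By (b), their ranks add up to at most one. As $H^n\neq0$, we conclude that $H^j=0$ for $j\neq n$, and that $H^n$ is a torsion-free group of rank one which maps onto $\Z$. Thus $H^n\cong\Z$. Since $G$ is of type $FP$, it is a PD$(n)$-group \cite[\S VIII.10]{Bro}.
\end{proof}

\section{Some applications}\label{sec:apps}

\subsection{Menger boundaries}

\begin{proof}[Proof of Corollary \ref{cor:menger}]
The universal Menger compactum of dimension $m$ is locally $(m-1)$-connected, and its $m$-th cohomology group is infinitely generated. By \eqref{eq:BM}, $G$ has dimension $m+1$ and is not a Poincar\'e duality group. Theorem \ref{thm:A} gives an infinite-index quasiconvex subgroup $A$ with $\cd(A)=m+1$. Its limit set is homeomorphic to $\partial A$, which has dimension $m$ by \cite{BM}.
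\end{proof}

\subsection{Hyperbolic $3$-manifold groups}

\begin{proof}[Proof of Corollary \ref{cor:three}]
The conditions are necessary, by Theorem \ref{thm:strebel} and because the boundary of a closed hyperbolic $3$-manifold group is $S^2$.

Conversely, if they hold, then $G$ is a PD$(3)$-group by Theorem \ref{thm:A}. Hence $\partial G\cong S^2$ \cite{BM}. By the work of Markovic \cite{Mar} and Ha\"issinsky \cite{Hai}, a cubulated hyperbolic group with this boundary is virtually a cocompact Kleinian group. So $G$ is quasi-isometric to $\mathbb H^3$, and therefore acts properly and cocompactly on $\mathbb H^3$ by isometries \cite{Tuk}. The action is free because $G$ is torsion-free.
\end{proof}

\end{document}
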